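\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\def\Q{{\mathbb Q}}
\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\C{{\mathbb C}}
\def\B{{\mathbb B}}
\def\OO{\mathscr{O}}
\def\F{\mathcal{F}}
\def\U{\mathrm{U}}
\def\SU{\mathrm{SU}}
\def\ee{\mathbf{e}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title[Kodaira dimension of ball quotients]
{The Kodaira dimension of ball quotients via two volume estimates}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the ball quotient attached to a Hermitian lattice of signature $(1,n)$ is of general type whenever $n\geq14$ and the imaginary quadratic field has discriminant other than $-3,-4,-8$.
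This contains the main theorem of Horinaga, Maeda and Yamauchi, and shows that their finite set of possible exceptions is empty.
The proof counts modular forms of large weight.
Disjoint horoballs bound the conditions imposed by the cusps, and Siegel's mean value formula bounds those imposed by the branch divisor.
No cusp form of low weight is needed.
\end{abstract}

\maketitle

\section{Main results}

Modular varieties of large dimension tend to be of general type.
Tai \cite{Tai82} proved this for the moduli spaces of principally polarized abelian varieties, and the orthogonal case was treated by Gritsenko, Hulek and Sankaran \cite{GHS07,GHS08} and by Ma \cite{Ma18}.
This paper concerns the unitary groups $\U(1,n)$.

Let $E\subset\C$ be the imaginary quadratic field of discriminant $-D$, and let $(L,h)$ be a Hermitian $\OO_E$-lattice of signature $(1,n)$.
Put $V=L\otimes_{\OO_E}E$ and $V_\C=V\otimes_E\C$.
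We study the quasi-projective variety
\[
\F_L=\Gamma\backslash\B^n,\qquad \Gamma=\U(L,h),\qquad
\B^n=\{[v]\in\mathbb P(V_\C)\mid h(v,v)>0\}.
\]
Our aim is a short proof of the following theorem of Horinaga, Maeda and Yamauchi.

\begin{thm}[{\cite[Theorem 1.1]{HMY25}}]\label{thm:HMY}
Consider the pairs $(E,L)$ with $n>12$ even and $D>3$ odd.
\begin{enumerate}
\item Up to isometry and scaling, $\F_L$ fails to be of general type for only finitely many of them.
\item If $n>207$ or $D>2557$, then $\F_L$ is of general type.
\end{enumerate}
\end{thm}

Both parts are contained in the statement that we prove.

\begin{thm}\label{thm:main}
If $n\geq14$ and $D\neq3,4,8$, then $\F_L$ is of general type for every $L$.
\end{thm}

An arithmetic subgroup of $\U(V)$ preserves a lattice, and a finite cover of a variety of general type is of general type. This gives the following consequence.

\begin{cor}
For the same $n$ and $D$, the quotient of $\B^n$ by any arithmetic subgroup of $\U(V)$ is of general type.
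\end{cor}

The proof in \cite{HMY25} spends $n$ of the $n+1$ units of the canonical weight on one cusp form.
That form is obtained from Arthur's multiplicity formula, together with an existence theorem for newforms which rests on trace formulas and machine computation.
The remaining unit has to absorb the branch divisor, whose components are estimated by an extension of Prasad's volume formula \cite{Mae24,MO25}.
Horinaga and Maeda have since refined the analysis of singularities and carried the automorphic method to other domains \cite{HM26a,HM26b}.

We return instead to the method of \cite{Tai82}, and count all the vanishing conditions at the full canonical weight.
Each obstruction is compared directly with the volume of $\F_L$, so that no covolume has to be computed.

The ingredients have the following origins.
Disjoint cusp neighborhoods go back to Shimizu's lemma, and were used for volume bounds by Parker \cite{Par98} and Hwang \cite{Hwa04}.
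Bakker and Tsimerman \cite{BT18} used them to prove positivity of the canonical bundle for torsion-free groups.
They also remark that, for neat groups, bigness follows from comparing the volume of the horoballs with the total volume.
Section \ref{sec:cusp} carries out this comparison in the presence of torsion.
The reduction of the reflective obstruction to a ratio of volumes (Lemma \ref{lem:taylor}) follows \cite{GHS08,Mae24,HMY25}, and Ma \cite{Ma18} bounded the orthogonal analogue of this ratio uniformly in the lattice.
That the relative volume of a Heegner divisor is a product of local densities goes back to Siegel; see \cite{Kud03}.
What we add is to apply this to all reflective vectors of a given norm at once, and to sum over the norms by an elementary inequality (Lemma \ref{lem:local}).
In this way we need not classify the reflective vectors or their orthogonal complements.

\section{Strategy of the proof}

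\subsection{Obstruction spaces}
From now on we assume $D>4$ and $n\geq3$, and we put $N=n+1$.
Let $\overline{\F_L}$ be the toroidal compactification \cite{AMRT10}, and let $k$ be a positive even integer.
A modular form $F\in M_{Nk}(\Gamma)$ defines a $k$-canonical form on the smooth locus of $\overline{\F_L}$ if
\begin{enumerate}
\item[(A)] $F$ vanishes to order at least $k$ at every cusp, and
\item[(B)] $F$ vanishes to order at least $k$ along every ramification divisor of $\B^n\to\F_L$.
\end{enumerate}
Let $A_k$ and $B_k$ be the quotients of $M_{Nk}(\Gamma)$ by the subspaces defined by (A) and by (B), respectively.
We call them the \emph{cusp} and the \emph{reflective obstruction space}.

\subsection{Estimation of the obstruction spaces}
The following two estimates are the core of the paper. Limits are taken over even $k$.

\begin{thm}\label{thm:cusp}
We have $\displaystyle\limsup_{k\to\infty}\frac{\dim A_k}{\dim M_{Nk}(\Gamma)}\leq\Bigl(\frac{4\pi}{n+1}\Bigr)^n$.
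\end{thm}

\begin{thm}\label{thm:refl}
If $n\geq14$, then $\displaystyle\limsup_{k\to\infty}\frac{\dim B_k}{\dim M_{Nk}(\Gamma)}\leq\frac7{10}$.
\end{thm}

For $n\geq14$ the two bounds add up to less than $1$.
As in \cite{HMY25}, the singularities impose no further condition, by a theorem of Behrens.

\begin{thm}[{\cite[Theorem 1]{Beh12}}]\label{thm:sing}
If $n\geq14$ and $D\neq3,4,8$, then $\overline{\F_L}$ has canonical singularities.
Thus pluricanonical forms on its smooth locus extend to any resolution.
\end{thm}

\subsection{Organization of the paper}
Section \ref{sec:forms} recalls the growth of the spaces of modular forms.
Theorems \ref{thm:cusp} and \ref{thm:refl} are proved in Sections \ref{sec:cusp} and \ref{sec:refl}, and Theorem \ref{thm:main} in Section \ref{sec:end}.
Behrens proves Theorem \ref{thm:sing} for $n\geq13$.
Appendix \ref{app} gives a short independent proof in our range, which a reader who accepts \cite{Beh12} may skip.

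\section*{Notation and conventions}
The form $h$ is linear in the first variable.
A lattice in $V$ is a finitely generated $\OO_E$-submodule $\Lambda$ spanning $V$; it need not be free or integral.
Its dual is $\Lambda^\vee=\{x\in V\mid h(x,\Lambda)\subset\OO_E\}$.
For a prime $p$ we write $\OO_p=\OO_E\otimes\Z_p$, $\Lambda_p=\Lambda\otimes\Z_p$ and $V_p=V\otimes\Q_p$, and we put $V_\infty=V_\C$.
The class number of $E$ is $h_E$, and $\lambda$ denotes Lebesgue measure.

Since $D>4$, we have $\OO_E^\times=\{\pm1\}$.
Hence an element of $\Gamma$ has determinant $\pm1$, and it acts by $\pm1$ on any $E$-line that it preserves.

\section{Modular forms on complex balls}\label{sec:forms}

A \emph{modular form of weight $\kappa$} is a $\Gamma$-invariant holomorphic function on $\{v\in V_\C\mid h(v,v)>0\}$ which is homogeneous of degree $-\kappa$.
These functions form the space $M_\kappa(\Gamma)$.
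By the Koecher principle, no condition at the cusps is needed in dimension at least $2$.

We measure volumes on $\B^n$ by $\omega^n$, where $\omega=-\frac{i}{2\pi}\partial\bar\partial\log h(v,v)$, and on sub-balls of dimension $n-1$ by $\omega^{n-1}$.
We shall use two kinds of affine charts, in which $u=h(v,v)$ equals $1-|z|^2$ with $z\in\C^n$, or $2\operatorname{Im}\tau-|w|^2$ with $(\tau,w)\in\C\times\C^{n-1}$.
In both of them the complex Hessian of $-\log u$ has determinant $u^{-n-1}$, so that
\begin{equation}\label{eq:volform}
\omega^n=\frac{n!}{\pi^n}\,u^{-n-1}\,d\lambda .
\end{equation}
The number $\vol(\F_L)$ is the Hirzebruch--Mumford volume of $\Gamma$.
The proportionality principle (\cite[Corollary 3.5]{Mum77}; see also \cite[Proposition 2.3]{Mae24}) states that, for even $\kappa\to\infty$,
\begin{equation}\label{eq:HM}
\dim M_\kappa(\Gamma)=\vol(\Gamma\backslash\B^n)\,\frac{\kappa^n}{n!}+o(\kappa^n).
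\end{equation}
It holds for every arithmetic unitary group over $E$ of signature $(1,n)$ with $n\geq2$.

\section{Cusp obstructions}\label{sec:cusp}

\subsection{Fourier--Jacobi expansions}\label{subsec:FJ}
We first recall the standard description of a cusp.
Let $I\subset V$ be an isotropic line.
Its stabilizer in $\Gamma$ is $\{\pm1\}\times\Gamma_I$, where $\Gamma_I$ fixes $I$ pointwise.
For $0\neq e\in I\otimes_E\C$, the transvections $v\mapsto v-is\,h(v,e)e$ with $s\in\R$ meet $\Gamma$ in an infinite cyclic group.
We rescale $e$ so that this group is generated by
\[
t_e\colon v\mapsto v-i\,h(v,e)e .
\]
This determines $e=e_I$ up to a factor of absolute value $1$.

Choose an isotropic $e'\in V_\C$ with $h(e',e)=1$, and give $W=\{e,e'\}^\perp$ the norm $|w|^2=-h(w,w)$.
Every point of $\B^n$ has a unique representative
\[
v=e'-i\tau e+w,\qquad u=h(v,v)=2\operatorname{Im}\tau-|w|^2>0 .
\]
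The group $\Gamma_I$ preserves this set of representatives and the function $u$, and $t_e$ acts by $\tau\mapsto\tau+1$.
Put $q=\exp(2\pi i\tau)$.
Then $\Delta_I=\Gamma_I/\langle t_e\rangle$ acts by maps of the form $(q,w)\mapsto(c_\gamma(w)q,\gamma w)$.
Its action on $W$ is faithful, because a unitary map that fixes $e$ and is trivial modulo $e$ is one of the above transvections.
This action makes $\Delta_I$ a crystallographic group of $W$, and we write $\lambda_I$ for the Lebesgue measure of a fundamental domain.
The compactification $\overline{\F_L}$ is obtained at this cusp by adding the divisor $q=0$ and dividing by $\Delta_I$.

A modular form has an expansion $F=\sum_{j\geq0}\theta_j(w)q^j$.
Condition (A) means that $\theta_j=0$ for all $j<k$ and all $I$.
The coefficient $\theta_j$ lies in the space $\Theta_{I,j}$ of holomorphic functions $\theta$ on $W$ such that $\theta(w)q^j$ is $\Delta_I$-invariant.

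\begin{lem}\label{lem:theta}
We have $\dim\Theta_{I,j}=\lambda_I(2j)^{n-1}+o(j^{n-1})$.
\end{lem}
\begin{proof}
Let $\Delta^0\subset\Delta_I$ be the subgroup acting on $W$ by translations.
The functions $\theta$ for which $\theta q^j$ is $\Delta^0$-invariant are the sections of the $j$-th power of a line bundle on the torus $W/\Delta^0$.
Since $|q|=\exp(-\pi u-\pi|w|^2)$ and $u$ is invariant, $|\theta|^2\exp(-2\pi j|w|^2)$ is a metric on this power.
Its Chern form is $2j$ times the Euclidean K\"ahler form.
By Riemann--Roch, the space of sections has dimension $(2j)^{n-1}\lambda(W/\Delta^0)$ for $j\geq1$.
The finite group $\Delta_I/\Delta^0$ acts faithfully on the torus.
By the holomorphic Lefschetz formula, its nontrivial elements have trace $O(j^{n-2})$ on this space, and the claim follows by averaging the traces.
\end{proof}

\subsection{Horoballs}
Put
\[
U_I=\{[v]\in\B^n\mid h(v,v)>2|h(v,e_I)|^2\}=\{u>2\}.
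\]
Then $\gamma U_I=U_{\gamma I}$ for all $\gamma\in\Gamma$.

\begin{lem}\label{lem:disjoint}
If $I\neq J$, then $U_I\cap U_J=\emptyset$.
\end{lem}
\begin{proof}
Write $e=e_I$ and $f=e_J$.
The signature forces $h(e,f)\neq0$.
The number $\tr(t_et_f)=N-|h(e,f)|^2$ lies in $\OO_E\cap\R=\Z$, so $|h(e,f)|\geq1$.

Let $h(v,v)=1$, and write $e=av+e_0$ and $f=bv+f_0$ with $e_0,f_0$ in the negative definite space $v^\perp$.
As $e$ and $f$ are isotropic, $e_0$ and $f_0$ have lengths $|a|$ and $|b|$.
The Cauchy--Schwarz inequality gives $1\leq|h(e,f)|\leq2|a||b|$.
But $[v]\in U_I\cap U_J$ would mean $|a|^2<1/2$ and $|b|^2<1/2$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:cusp}}
Let $I$ run over representatives of the finitely many cusps.
By Lemma \ref{lem:disjoint}, the sets $\Gamma_I\backslash U_I$ embed disjointly in $\F_L$.
We integrate \eqref{eq:volform} over them, using $0\leq\operatorname{Re}\tau<1$ and $d\operatorname{Im}\tau=du/2$:
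\[
\vol(\F_L)\geq\sum_I\frac{n!}{\pi^n}\,\lambda_I\int_2^\infty\frac{du}{2u^{n+1}}
=\frac{(n-1)!}{2(2\pi)^n}\sum_I\lambda_I .
\]
The space $A_k$ embeds in $\bigoplus_I\bigoplus_{j<k}\Theta_{I,j}$.
Lemma \ref{lem:theta} therefore gives
\[
\dim A_k\leq\frac{2^{n-1}k^n}{n}\sum_I\lambda_I+o(k^n)
\leq\vol(\F_L)\frac{(4\pi k)^n}{n!}+o(k^n).
\]
Now divide by \eqref{eq:HM} with $\kappa=Nk$. \qed

\section{Reflective obstructions}\label{sec:refl}

\subsection{Ramification divisors}\label{subsec:mirrors}
Suppose that $\gamma\in\Gamma\smallsetminus\{\pm1\}$ fixes a divisor of $\B^n$ pointwise.
Then $\gamma$ has finite order and has two eigenvalues, of multiplicities $n$ and $1$.
They cannot be conjugate over $E$, so both are $\pm1$.
Thus $\pm\gamma$ is a reflection
\[
\sigma_r\colon x\mapsto x-\frac{2h(x,r)}{h(r,r)}\,r,\qquad r\in V,\quad h(r,r)<0 .
\]
When $\sigma_r\in\Gamma$, we call $H_r=\B^n\cap\mathbb P(r^\perp)$ a \emph{mirror}.
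So the ramification divisors are the mirrors, and the ramification index is $2$.
The mirrors form finitely many $\Gamma$-orbits, as the branch divisor is algebraic.

The stabilizer of $H_r$ is $\{\pm1\}\times\Gamma_r$, where $\Gamma_r$ fixes $r$.
The group $\Gamma_r$ is an arithmetic subgroup of $\U(r^\perp)$.
It acts faithfully on $\B^n$, and it acts on $H_r$ with kernel $\{1,-\sigma_r\}$.
Summing over representatives of the orbits of mirrors, we define
\[
\delta=\frac12\sum_{H_r}\frac{\vol(\Gamma_r\backslash H_r)}{\vol(\F_L)} .
\]

\begin{lem}\label{lem:taylor}
We have $\displaystyle\limsup_{k\to\infty}\frac{\dim B_k}{\dim M_{Nk}(\Gamma)}\leq\frac74\,\delta$.
\end{lem}
\begin{proof}
Expand $F\in M_{Nk}(\Gamma)$ as $F(v+tr)=\sum_jF_j(v)t^j$, where $v\in r^\perp$.
Then $F_j\in M_{Nk+j}(\Gamma_r)$, and $F_j=0$ for odd $j$ because $F$ is invariant under $\sigma_r$.
Hence $B_k$ embeds in the sum of the spaces $M_{Nk+j}(\Gamma_r)$, taken over the orbits of mirrors and the even $j$ with $0\leq j<k$.
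By \eqref{eq:HM} in dimension $n-1$, this sum has dimension
\[
\delta\vol(\F_L)\,\frac{(Nk+k)^n-(Nk)^n}{n!}+o(k^n).
\]
Divide by \eqref{eq:HM}, and note that $(1+1/N)^n-1<\exp(1)-1<7/4$.
\end{proof}

To estimate $\delta$, we express it as a mean value.
For $h(r,r)<0$ consider the tube
\[
T_r=\{[v]\in\B^n\mid |h(v,r)|^2<-h(r,r)h(v,v)\},
\]
which depends only on the line through $r$.

\begin{lem}\label{lem:tube}
The number of mirrors $H_r$ with $z\in T_r$ has mean value $(2^n-1)\delta$ over $z\in\F_L$.
\end{lem}
\begin{proof}
By unfolding, the orbit of $H_r$ contributes $\vol(\Gamma_r\backslash T_r)$ to the integral of this number over $\F_L$.
Choose ball coordinates $z=(z',z_n)$ with $H_r=\{z_n=0\}$, and put $c=1-|z'|^2$.
Then $T_r=\{|z_n|^2<c/2\}$, and the projection $z\mapsto z'$ is $\Gamma_r$-equivariant.
Integrating \eqref{eq:volform} along its fibers gives
\[
\frac{n!}{\pi^n}\int_{|z_n|^2<c/2}\frac{d\lambda(z_n)}{(c-|z_n|^2)^{n+1}}
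=(2^n-1)\,\frac{(n-1)!}{\pi^{n-1}}\,c^{-n},
\]
which is $2^n-1$ times the density of $\omega^{n-1}$ on $H_r$.
Since $\Gamma_r$ acts on $H_r$ with a kernel of order $2$, we obtain $\vol(\Gamma_r\backslash T_r)=\frac12(2^n-1)\vol(\Gamma_r\backslash H_r)$.
\end{proof}

\subsection{Siegel's mean value formula}
Normalize the Haar measures on $E\otimes\Q_p$ and on $\C$ so that $\OO_p$ and $\C/\OO_E$ have measure $1$.
Fix an orthogonal basis of $V$, with norms $d_1,\dots,d_N$.
For $p\leq\infty$, let $\mu_p$ be $|d_1\cdots d_N|_p$ times the product measure on $V_p$ in this basis.
By the product formula, $\prod_p\mu_p$ is the Tamagawa measure of $V\otimes\mathbb A_\Q$.
We have
\begin{equation}\label{eq:measures}
\mu_\infty=(2/\sqrt D)^N\lambda,\qquad
\mu_p(\Lambda_p)\,\mu_p(\Lambda_p^\vee)=1\quad(p<\infty)
\end{equation}
for every lattice $\Lambda$, where $\lambda$ refers to coordinates $(x_0,x')\in\C\times\C^n$ with $h(x,x)=|x_0|^2-|x'|^2$.
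Indeed, the second identity is clear for the lattice spanned by the basis, and its left side does not depend on $\Lambda$, because duality reverses inclusions and preserves indices.

For $m\in\Q_p^\times$, let $\nu_{p,m}=d\mu_p/dh$ be the fiber measure on the quadric $h(x,x)=-m$ in $V_p$.
Thus $\mu_p=\int\nu_{p,m}\,dm$, where $dm$ is the usual measure on $\Q_p$ or $\R$.

\begin{thm}[Siegel, Weil \cite{Wei65,Wei82}; see also \cite{Ono68}]\label{thm:SW}
Let $\Lambda\subset V$ be a lattice, let $m\in\Q_{>0}$, and let $f\geq0$ be a Borel function on $V_\C$.
If $dg$ is the invariant probability measure, then
\[
\int_{\SU(\Lambda)\backslash\SU(V_\C)}\ \sum_{\substack{x\in\Lambda\\ h(x,x)=-m}}f(g^{-1}x)\,dg
=\int f\,d\nu_{\infty,m}\cdot\prod_{p<\infty}\nu_{p,m}(\Lambda_p).
\]
\end{thm}

This is the classical form of the adelic identity that one obtains by unfolding.
The quadric is the homogeneous space $\SU(V)/\SU(x^\perp)$ by Witt's theorem, and both groups have Tamagawa number $1$ \cite[Chapter IV]{Wei82}.
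Strong approximation for $\SU(V)$ reduces the adelic integral to the one displayed.

We take for $f$ the characteristic function of $\{|x_0|^2<m\}$.
Then $f(g^{-1}x)=1$ exactly when $g$ moves the center of the ball into $T_x$.
Since the ball $|x'|^2<t$ has Lebesgue measure $\pi^nt^n/n!$, we find
\[
\int f\,d\nu_{\infty,m}
=\Bigl(\frac2{\sqrt D}\Bigr)^N\int_{|x_0|^2<m}\frac{\pi^n(m+|x_0|^2)^{n-1}}{(n-1)!}\,d\lambda(x_0)
=(2^n-1)\Bigl(\frac{2\pi}{\sqrt D}\Bigr)^N\frac{m^n}{n!}.
\]
Mean values do not change on passing to a subgroup of finite index.
So if $\Lambda$ is $\Gamma$-stable, the number of $x\in\Lambda$ with $h(x,x)=-m$ and $z\in T_x$ has mean value
\begin{equation}\label{eq:mean}
\frac{2^n-1}{n!}\Bigl(\frac{2\pi}{\sqrt D}\Bigr)^N m^n\prod_{p<\infty}\nu_{p,m}(\Lambda_p)
\end{equation}
over $z\in\F_L$.

\subsection{Local densities of roots}
For a lattice $\Lambda$ and $m\in\Q_{>0}$ put
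\[
\Lambda(m)=\Lambda\cap\tfrac m2\Lambda^\vee .
\]
A \emph{root} of $\Lambda$ is a vector $r$ with $h(r,r)=-m$ and $r\in\Lambda(m)$ for some $m>0$.
The completion $\Lambda(m)_p$ depends only on $l=\ord_pm$.
For $l\in\Z$ and $s\geq1$ we define
\[
\beta_p(l)=p^{lN}\mu_p\{x\in\Lambda(p^l)_p\mid\ord_ph(x,x)=l\},\qquad
Z_p(s)=\sum_{j\in\Z}p^{-s|j|}=\frac{1+p^{-s}}{1-p^{-s}}.
\]
The next lemma is the source of the uniformity in $L$.

\begin{lem}\label{lem:local}
For every lattice $\Lambda$ and every prime $p$, we have $\sum_l\beta_p(l)\leq|2|_p^{-N}Z_p(N)$.
If $p\nmid2D$, then $\sum_l\beta_p(l)\leq(1-p^{-1})Z_p(N)$.
\end{lem}
\begin{proof}
Choose a $\Z_p$-basis $y_1,\dots,y_{2N}$ of $\Lambda_p$ and integers $a_i$ such that the $p^{-a_i}y_i$ form a basis of $\Lambda_p^\vee$.
By \eqref{eq:measures}, $\mu_p(\Lambda_p)=\prod_ip^{-a_i/2}$.
The vectors $p^{\max(0,l-a_i)}y_i$ form a basis of $\Lambda_p\cap p^l\Lambda_p^\vee$.
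Therefore
\begin{equation}\label{eq:AMGM}
p^{lN}\mu_p(\Lambda_p\cap p^l\Lambda_p^\vee)=\prod_{i=1}^{2N}p^{-|l-a_i|/2}
\leq\frac1{2N}\sum_{i=1}^{2N}p^{-N|l-a_i|}
\end{equation}
by the inequality of arithmetic and geometric means.
The sum of the right side over $l$ is $Z_p(N)$.
This proves the first claim for odd $p$.
For $p=2$ we have $\Lambda(2^l)=\Lambda\cap2^{l-1}\Lambda^\vee$, and the shift of $l$ costs a factor $2^N$.

Now let $p\nmid2D$.
Then $\Lambda_p$ has an orthogonal $\OO_p$-basis, and the $a_i$ are the valuations of the norms of its members, each taken twice.
Suppose first that they are not all equal, say $a_1=a_2\neq a_3=a_4$.
For every $l$, the first four factors in \eqref{eq:AMGM} have product at most $p^{-1}$.
Applying the inequality of the means to the other $2N-4$ factors, we get
\[
\sum_l\beta_p(l)\leq p^{-1}Z_p(N-2)\leq2p^{-1}\leq1-p^{-1}.
\]

Suppose next that all $a_i$ equal $a$.
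For $x\in\Lambda(p^l)_p$ we have $\ord_ph(x,x)\geq a+2\max(0,l-a)$, so $\beta_p(l)=0$ unless $l=a$.
The number $\beta_p(a)$ is the proportion of vectors of nonzero norm for the nondegenerate Hermitian form $p^{-a}h$ on $\Lambda_p/p\Lambda_p$.
Such a form takes each value in $\mathbb F_p^\times$ exactly $p^{N-1}(p^N-\chi^N)$ times, where $\chi=1$ if $p$ splits and $\chi=-1$ if $p$ is inert.
Hence $\beta_p(a)\leq(1-p^{-1})(1+p^{-N})$.
\end{proof}

Let $1/c_p$ be the additive measure of the group of norms of $\OO_p^\times$ in $\Z_p$.
Thus $c_p=p/(p-1)$ if $p\nmid D$, and $c_p=2p/(p-1)$ if $p\mid D$.
Put $C_E=h_E\prod_{p\mid2D}c_p$.

\begin{prop}\label{prop:delta}
For every $L$ we have
$\displaystyle\delta\leq\frac{C_E\,\zeta(N)^2}{2\cdot n!}\Bigl(\frac{4\pi}{\sqrt D}\Bigr)^N$.
\end{prop}
\begin{proof}
Let $\Lambda$ be a $\Gamma$-stable lattice, $m\in\Q_{>0}$ and $l=\ord_pm$.
Multiplication by $\OO_p^\times$ preserves $\Lambda(m)_p$ and $\mu_p$.
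Hence $\nu_{p,m'}(\Lambda(m)_p)$ is constant as $m'$ runs over the multiples of $m$ by norms of units, a set of measure $p^{-l}/c_p$.
Integrating over this set gives
\[
p^{-l}c_p^{-1}\,\nu_{p,m}(\Lambda(m)_p)\leq p^{-lN}\beta_p(l),
\qquad\text{that is,}\qquad
p^{ln}\,\nu_{p,m}(\Lambda(m)_p)\leq c_p\beta_p(l).
\]
A positive rational number is determined by its valuations.
So Lemma \ref{lem:local} and the inequality $\prod_pZ_p(N)\leq\zeta(N)^2$ yield
\[
\sum_{m\in\Q_{>0}}m^n\prod_p\nu_{p,m}(\Lambda(m)_p)
\leq\prod_p\Bigl(c_p\sum_l\beta_p(l)\Bigr)
\leq2^N\zeta(N)^2\prod_{p\mid2D}c_p .
\]
We apply \eqref{eq:mean} to each $\Lambda(m)$ and sum over $m$.
It follows that the number of roots $r$ of $\Lambda$ with $z\in T_r$ has mean value at most
\begin{equation}\label{eq:roots}
\frac{2^n-1}{n!}\Bigl(\frac{4\pi}{\sqrt D}\Bigr)^N\zeta(N)^2\prod_{p\mid2D}c_p .
\end{equation}

Now fix representatives $\mathfrak a$ of the $h_E$ ideal classes, and let $H_r$ be a mirror.
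After rescaling $r$, we have $Er\cap L=\mathfrak ar$ for one of them.
The lattice $\Lambda=\mathfrak a^{-1}L$ is $\Gamma$-stable, and $Er\cap\Lambda=\OO_Er$.
For $x\in\Lambda$ we have $x-\sigma_rx\in Er\cap\Lambda$, which says that $2h(x,r)/h(r,r)\in\OO_E$.
Thus $r$ and $-r$ are roots of $\Lambda$.
By Lemma \ref{lem:tube}, $(2^n-1)\delta$ is therefore at most $h_E/2$ times \eqref{eq:roots}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:refl}}
We claim that $C_E\leq\frac{14}3(D/7)^7$.
For $D=7,8,11$ we have $h_E=1$ and $C_E=14/3,\ 4,\ 22/5$, respectively.
In all other cases $D\geq15$.
Counting the reduced forms $(a,b,c)$, for which $-a<b\leq a\leq\sqrt{D/3}$, gives $h_E\leq D$.
Also $\prod_{p\mid2D}c_p\leq2D$, since $c_p\leq p$ for odd $p$, while $c_2=2$ for odd $D$ and $c_2=4$ when $4\mid D$.
Hence $C_E\leq2D^2=98(D/7)^2$, and the claim follows from $(D/7)^5>21$.

For $N\geq15$ the claim gives $C_ED^{-N/2}\leq\frac{14}3\,7^{-N/2}$.
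We have $4\pi/\sqrt7<4.75$, and $4.75^{n+1}/n!$ decreases for $n\geq14$.
Moreover $4.75^{15}<1.42\cdot10^{10}$, $14!>8.7\cdot10^{10}$ and $\zeta(15)^2<1.01$.
Proposition \ref{prop:delta} now shows that
\[
\delta\leq\frac73\,\zeta(15)^2\,\frac{4.75^{15}}{14!}<\frac73\cdot1.01\cdot\frac16<\frac25 .
\]
The theorem follows from Lemma \ref{lem:taylor}. \qed

\section{Completion of the proof of the main theorem}\label{sec:end}

Let $n\geq14$ and $D\neq3,4,8$.
Then $(4\pi/(n+1))^n<0.84^{14}<1/10$.
By Theorems \ref{thm:cusp} and \ref{thm:refl}, for large even $k$ the forms satisfying both (A) and (B) make up a space of dimension at least $\frac15\dim M_{Nk}(\Gamma)$.

Let $F$ be such a form.
Let $\Omega$ be the contraction of a constant holomorphic volume form on $V_\C$ with the Euler vector field.
It is homogeneous of degree $N$, and $\Gamma$ preserves it up to sign.
So $F\Omega^{\otimes k}$ is a $\Gamma$-invariant $k$-canonical form on $\B^n$.
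We check that the induced form on $\overline{\F_L}$ is holomorphic at the general point of every divisor.
Only the branch divisors and the boundary need attention.

At a general point of a mirror, the quotient map is $(t,y)\mapsto(t^2,y)$.
Here (B) suffices, because $t^k(dt\wedge dy)^{\otimes k}=2^{-k}(d(t^2)\wedge dy)^{\otimes k}$.
At a general boundary point, $(q,w)$ are local coordinates on $\overline{\F_L}$, because $\Delta_I$ acts faithfully on $W$.
Here $\Omega$ is a constant multiple of $q^{-1}dq\wedge dw$, so (A) suffices.

The form is thus holomorphic on the smooth locus of $\overline{\F_L}$.
By Theorem \ref{thm:sing}, it extends to a resolution $Y$.
Hence, for even $k\to\infty$,
\[
h^0(Y,kK_Y)\geq\frac15\vol(\F_L)\frac{(Nk)^n}{n!}+o(k^n),
\]
and $Y$ is of general type.
This proves Theorem \ref{thm:main}.
An even $n>12$ is at least $14$, and an odd $D>3$ differs from $3,4,8$.
So Theorem \ref{thm:HMY} follows, with no exceptions in part (1). \qed

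\appendix
\section{Canonical singularities}\label{app}

In this appendix we prove Theorem \ref{thm:sing}, so we assume $n\geq14$ and $D\neq3,4,8$.
Write $\ee(x)=\exp(2\pi ix)$.
The \emph{age} of a linear map of finite order with eigenvalues $\ee(a_j)$, $0\leq a_j<1$, is $\sum_ja_j$.

\subsection{The Reid--Tai criterion}
We use the following form of the criterion, proved by the standard argument (compare \cite{Tai82}).

\begin{lem}\label{lem:RT}
Let $G\subset\mathrm{GL}_n(\C)$ be a finite group in which every $g$ with $g^2\neq1$ has age at least $1$.
Then $\C^n/G$ has canonical singularities.
\end{lem}
\begin{proof}
Let $\eta$ be a local pluricanonical form on the smooth locus of $\C^n/G$.
By Hartogs' theorem, it pulls back to a holomorphic form on any smooth finite cover.
Let $P$ be a prime divisor on a resolution $Y$, and let $\widetilde Y$ be the normalization of $Y$ in the function field of $\C^n$.
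Over a general point of $P$, the map $\widetilde Y\to Y$ has the form $(t,y)\mapsto(t^b,y)$, and some $g\in G$ of order $b$ acts by $(t,y)\mapsto(\ee(1/b)t,y)$.

If $g$ has age less than $1$, then $g^2=1$, so $g$ is the identity or a reflection.
In this case $Y\to\C^n/G$ factors locally through the smooth variety $\C^n/\langle g\rangle$, and $\eta$ is holomorphic along $P$.
Otherwise, choose linear coordinates with $x_j\circ g=\ee(a_j)x_j$.
On $\widetilde Y$ the function $x_j$ is divisible by $t^{ba_j}$.
So $dx_1\wedge\dots\wedge dx_n$ vanishes along $t=0$ to order at least $b\sum a_j-1\geq b-1$, which is the order of $d(t^b)\wedge dy$.
Again $\eta$ is holomorphic along $P$.
\end{proof}

\subsection{Galois orbits of roots of unity}

\begin{lem}\label{lem:orbit}
Let $0\leq\alpha<1/2$.
Let $\ee(b_1),\dots,\ee(b_s)$ be the conjugates over $E$ of a root of unity of order $d$, where $-\alpha\leq b_j<1-\alpha$, and put $c=\sum_j(b_j+\alpha)$.
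\begin{enumerate}
\item If $\alpha\geq1/15$, then $c\geq s/15$.
\item If $\alpha<1/15$ and $d\geq3$, then $c\geq1$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) If $s=1$, then $b_1\in\{0,1/2\}$ and $c\geq\alpha$.
Let $s\geq2$.
The discriminant $\prod_{i<j}(\ee(b_i)-\ee(b_j))^2$ is a nonzero element of $\OO_E$, so its absolute value is at least $1$.
By the inequality of the means,
\[
\binom s2\leq\sum_{i<j}|\ee(b_i)-\ee(b_j)|\leq2\pi\sum_{i<j}\bigl((b_i+\alpha)+(b_j+\alpha)\bigr)=2\pi(s-1)c .
\]
Thus $c\geq s/(4\pi)>s/15$.

(2) Put $b=\sum_jb_j\leq c$.
As $\ee(b)\in\OO_E^\times$, we have $b\in\frac12\Z$, and it suffices to show that $b>1/2$.
There are two cases.
Either (i) the conjugates are all the primitive $d$-th roots of unity, or (ii) $D\mid d$ and they comprise exactly one root from each complex conjugate pair of these.

Suppose $d\leq15$. Then all $b_j$ are positive.
In case (i), $b=s/2\geq1$.
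In case (ii), $d\in\{7,11,14,15\}$, and $b$ is at least the sum of the reduced fractions $a/d$ in $(0,1/2)$.
This sum is $6/7$, $15/11$, $9/14$ or $14/15$, respectively.

Suppose $d\geq16$.
On $[-1/15,1]$, the function $x+\frac4{15}\cos2\pi x$ has its local minima at $-1/15$ and $0.398\ldots$, with values $0.176\ldots$ and $0.184\ldots$, so it exceeds $1/6$.
Hence
\[
b>\frac s6-\frac4{15}\sum_j\cos2\pi b_j .
\]
The sum of all primitive $d$-th roots of unity is at most $1$.
In case (i), $s=\varphi(d)\geq6$ and $b>1-4/15$.
In case (ii), $d\neq18$ because $D\neq3$, so $s=\varphi(d)/2\geq4$ and $b>2/3-2/15=8/15$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:sing}}
The variety $\overline{\F_L}$ is locally the quotient of a tangent space, of $\B^n$ or of a chart $(q,w)$, by a finite stabilizer.
We verify the hypothesis of Lemma \ref{lem:RT}.

Let $\gamma\in\Gamma$ fix $[v]\in\B^n$.
Replacing $\gamma$ by $-\gamma$ if necessary, we may assume $\gamma v=\ee(-\alpha)v$ with $0\leq\alpha<1/2$.
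The tangent space is $\mathrm{Hom}(\C v,v^\perp)$.
So the age of $\gamma$ is the sum of the numbers $c$ of Lemma \ref{lem:orbit} over the irreducible factors over $E$ of its characteristic polynomial on $V$, where the eigenvalue on $v$ contributes $0$.
If $\alpha\geq1/15$, the age is at least $N/15\geq1$.
If $\alpha<1/15$, it is at least $1$ unless $\gamma^2=1$.

Let $\gamma\in\Delta_I$ fix a boundary point $(0,w)$.
Its linear part on $W\cong(I^\perp/I)\otimes_E\C$ has finite order and is defined over $E$.
By Lemma \ref{lem:orbit} (2) with $\alpha=0$, the age of $\gamma$ is at least $1$ unless this linear part has square $1$.
In that case $\gamma^2$ acts trivially on $W$, and so $\gamma^2=1$. \qed

\end{document}
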